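\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{open}{Open Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The critical dimension for extremal solutions of elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nonlinear eigenvalue problem
\begin{equation*}
-\Delta u=\lambda f(v),\quad -\Delta v=\gamma g(u)\quad\text{in }\Omega,\qquad u=v=0\quad\text{on }\partial\Omega,
\end{equation*}
where $\Omega\subset\R^n$ is a smooth bounded domain and $f,g$ are arbitrary positive, nondecreasing, convex and superlinear $C^2$ functions. For a single equation, Brezis asked in which dimensions the extremal solution is always bounded. The answer, due to Cabr\'e, Figalli, Ros-Oton and Serra, is $n\le 9$. Extremal solutions of the system are known to be bounded in these dimensions for exponential and for power nonlinearities.

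We show that for general $f$ and $g$ the answer is $n\le4$. In these dimensions every extremal solution of the system is bounded, in every domain. For each $n\ge5$ we construct smooth $f$ and $g$ for which both components of an extremal solution in the unit ball are unbounded. These nonlinearities are strictly convex and can be made to grow faster than any given function.

The regularity result extends to fully coupled cooperative systems with any number of equations and convex nonlinearities. The bound is global when $n\le 3$. When $n=4$ it holds in the interior, and it is global if the system becomes symmetric after multiplication by a constant, possibly indefinite, invertible symmetric matrix.
\end{abstract}

\maketitle

\noindent{\it\footnotesize 2020 Mathematics Subject Classification.} {\scriptsize 35J47, 35J57, 35B35, 35B45, 35B65.}\\
{\it\footnotesize Keywords: Elliptic systems, extremal solutions, stable solutions, symmetric systems, Brezis' problem, critical dimension.}

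\tableofcontents

\section{Introduction}\label{intro}

In \cite{cfrs}, Cabr\'e, Figalli, Ros-Oton and Serra answered a long-standing question of Brezis \cite{b}, see also \cite{bv}, about the problem
\begin{equation}\label{scalar}
-\Delta u=\lambda f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Here and below $\Omega\subset\R^n$, $n\ge2$, is a bounded domain with smooth boundary, and solutions are nonnegative. The nonlinearity is subject to the following condition.
\begin{enumerate}
\item[] Condition (R). The function $f\in C^2([0,\infty))$ is positive, nondecreasing and convex, and $f(s)/s\to\infty$ as $s\to\infty$.
\end{enumerate}
There is a number $\lambda^*\in(0,\infty)$ such that \eqref{scalar} has a minimal classical solution $u_\lambda$ for $0<\lambda<\lambda^*$ and no classical solution for $\lambda>\lambda^*$. The increasing limit $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is the extremal solution, and Brezis asked whether it is bounded in low dimensions.

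\begin{thmA}[\cite{cfrs}]
If $f$ satisfies (R) and $n\le9$, then the extremal solution of \eqref{scalar} is bounded.
\end{thmA}

The dimension is optimal, since $u^*=-2\log|x|$ when $f(u)=e^u$, $\Omega=B_1$ and $n\ge10$; see \cite{jl,bv}. Before \cite{cfrs}, boundedness had been proved by Crandall and Rabinowitz \cite{cr} for exponential and power-like nonlinearities, by Nedev \cite{n} for $n\le3$, and by Cabr\'e and Capella \cite{cc} in a ball. The case $n=4$ is due to Cabr\'e \cite{cab} in convex domains and to Villegas \cite{v2} in general domains. Recently, Huang, Zhou and Zou \cite{hzz} removed the sign condition on $f$ from the interior estimate in dimensions $n\le9$.

This paper is about the same question for the system
\begin{equation}\label{sys}
-\Delta u=\lambda f(v),\quad -\Delta v=\gamma g(u)\quad\text{in }\Omega,\qquad u=v=0\quad\text{on }\partial\Omega,
\end{equation}
where $f$ and $g$ satisfy (R). Minimal and extremal solutions of such systems were introduced by Montenegro in \cite{m}. On each ray $\gamma=\sigma\lambda$, $\sigma>0$, there is a threshold $\lambda^*=\lambda^*(\sigma)$ as above. The points $(\lambda^*,\sigma\lambda^*)$ form the critical curve, and the limit $(u^*,v^*)$ of the minimal solutions along the ray is the extremal solution at that point. Its regularity has been studied in the following cases.
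\begin{itemize}
\item Let $f(s)=g(s)=e^s$. Then extremal solutions are bounded for $n\le9$. This was proved by Cowan \cite{co1} under a restriction on $\sigma$, and by Dupaigne, Farina and Sirakov \cite{dfs} for all $\sigma$.
\item Let $f$ and $g$ be superlinear powers of $1+s$. Then extremal solutions are bounded in a range of dimensions that depends on the exponents and always contains $n\le10$; see Cowan \cite{co2} and Hajlaoui \cite{h}.
\item Let $f=g$. Aghajani and Cowan \cite{ac} obtained boundedness under conditions on the lower and upper limits of $ff''/(f')^2$ at infinity. They reach $n\le9$ when these limits are positive and equal.
\end{itemize}
For the related gradient system $-\Delta u=\lambda f'(u)g(v)$, $-\Delta v=\gamma f(u)g'(v)$, Cowan and Fazly \cite{cf} treated general classes of nonlinearities. They proved boundedness in convex domains for $n\le3$ and in a ball for $n\le9$. All of this suggests that Theorem A should hold for \eqref{sys}. To our knowledge, the question has remained open for arbitrary $f$ and $g$, and no unbounded extremal solution was known in a dimension below ten.

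We settle this question, and the critical dimension turns out to be different from the scalar one:
\begin{center}
{\it the extremal solutions of \eqref{sys} are bounded for all $\Omega$ and all $f,g$ satisfying (R) if and only if $n\le4$.}
\end{center}
Boundedness for $n\le4$ is Theorem \ref{thmtwo}. For $n\ge5$, Theorem \ref{thmsing} gives an unbounded radial extremal solution. In that example $f$ and $g$ may grow as fast as we wish, and the quotients $ff''/(f')^2$ and $gg''/(g')^2$ stay between two positive constants.

The regularity result is proved for the more general system
\begin{equation}\label{main}
-\Delta u_i=\lambda H_i(u)\quad\text{in }\Omega,\qquad u_i=0\quad\text{on }\partial\Omega,\qquad i=1,\dots,m,
\end{equation}
for $u=(u_i)_{i=1}^m$. We write $H=(H_i)_{i=1}^m$, and $\mathbb H=(\partial_jH_i)_{i,j=1}^m$ is its Jacobian matrix. We use two conditions. Under the first one, the threshold $\lambda^*$, the minimal solutions $u_\lambda$ and the extremal solution $u^*$ are defined as before; see Section \ref{secstab}. The second one says that the system is fully coupled.
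\begin{enumerate}
\item[] Condition (A). Each $H_i\in C^2([0,\infty)^m)$ is positive, convex and nondecreasing in every variable, and $\sum_iH_i(s)/|s|\to\infty$ as $|s|\to\infty$.
\smallskip
\item[] Condition (B). There are $\lambda_0\in(0,\lambda^*)$ and nonnegative functions $b_{ij}\in C(\overline\Omega)$ such that
\[
\partial_jH_i(u_\lambda)\ge b_{ij}\quad\text{in }\Omega\quad\text{for all }\lambda_0\le\lambda<\lambda^*,
\]
and the matrix $B=(\int_\Omega b_{ij})_{i,j=1}^m$ is irreducible. That is, for all $i,j$ there is $k\ge1$ with $(B^k)_{ij}>0$.
\end{enumerate}
For instance, (B) holds if $\mathbb H$ is bounded below, entry by entry, by a constant nonnegative irreducible matrix.

Our approach shares two notions with the work of Fazly \cite{f} on entire solutions of systems with a general nonlinearity. There, stability is expressed through a solution of the linearized system whose components do not change sign, and derivatives of $u$ are compared with that solution. The estimates close when the matrix $\mathbb H$ is symmetric. We use the following forms of these two notions.

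\begin{dfn}\label{stable}
A solution $u$ of \eqref{main} is stable if there is $\phi=(\phi_i)_{i=1}^m$ with positive components such that
\[
-\Delta\phi_i\ge\lambda\sum_{j=1}^m\partial_jH_i(u)\phi_j\quad\text{in }\Omega,\qquad i=1,\dots,m.
\]
\end{dfn}

\begin{dfn}\label{symm}
System \eqref{main} is symmetrizable if there is a constant, invertible, symmetric matrix $S$ such that $S\,\mathbb H(s)$ is symmetric for every $s\in[0,\infty)^m$.
\end{dfn}

The symmetric systems of \cite{f} are those with $S=I$. System \eqref{sys} is symmetrizable with the indefinite matrix $S=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For radial solutions of symmetric semilinear systems, the results of \cite{cf,f} display the scalar threshold $n=10$. Theorem \ref{thmsing} shows that, for the regularity problem, this threshold is lost when $S$ is indefinite.

For \eqref{sys}, the integral stability inequality of \cite{cf,dfs,f} involves only the geometric mean $\sqrt{f'(v)g'(u)}$. We therefore work directly with positive supersolutions of the linearized system and of its adjoint, and we compare two quantities with them.

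The first quantity is $\lambda H(u)-\lambda H(0)+u$, a modification of Nedev's test function $f(u)-f(0)$ from \cite{n}. It yields a pointwise bound of $H(u)$ by a Green potential. In four dimensions this bound provides a layer near the boundary on which $u$ is bounded. The second quantity is $-\partial_{ee}u$, which is a subsolution of the linearized system by the classical observation for convex equations. It yields a one-sided $L^1$ bound for the Hessian of $H(u)$ in the region enclosed by that layer, and in $\R^4$ this controls the Newtonian potential of $H(u)$. For a related local $L^1$ estimate of $f'(u)f(u)$ in the scalar case, see Figalli and Franceschini \cite{ff}.

The paper has three further sections. Section \ref{secstab} contains the stability of minimal solutions and the pointwise inequality for $H(u)$, in all dimensions. In Section \ref{secreg} we prove regularity for $n\le4$. In Section \ref{secsing} we construct the singular extremal solutions and state two open problems.

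\section{Stability and pointwise inequalities for systems}\label{secstab}

In this section (A) and (B) are assumed. Inequalities between vectors or matrices are meant entry by entry. We set $\one=(1,\dots,1)$ and $\|w\|_1=\sum_i\int_\Omega|w_i|$. The letters $c,C$ denote positive constants that do not depend on $\lambda\in[\lambda_0,\lambda^*)$.

Let $d(x)=\operatorname{dist}(x,\partial\Omega)$, let $G(x,y)=G(y,x)$ be the Dirichlet Green function of $-\Delta$ in $\Omega$, and write $G[h](x)=\int_\Omega G(x,y)h(y)\,dy$. We use the standard bounds
\begin{equation}\label{Glow}
G(x,y)\ge c\,d(x)d(y),\qquad c\,d\le G[1]\le C\,d,
\end{equation}
see \cite[Lemma 3.2]{bc}, and
\begin{equation}\label{Gup}
G(x,y)\le C|x-y|^{2-n}\min\Big\{1,\frac{d(x)}{|x-y|}\Big\}\qquad\text{for }n\ge3,
\end{equation}
see \cite[Theorem 3.3]{gw}. Since $\int_\Omega G[h]=\int_\Omega h\,G[1]$, it follows from \eqref{Glow} that for $h\ge0$
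\begin{equation}\label{hopf}
c\int_\Omega h\,d\le\int_\Omega G[h]\le C\int_\Omega h\,d\qquad\text{and}\qquad G[h]\ge c\,d\int_\Omega G[h].
\end{equation}

We recall how minimal solutions are obtained. Define
\begin{equation}\label{iter}
w^0=0,\qquad w^{k+1}=\lambda G[H(w^k)].
\end{equation}
These functions are nondecreasing in $k$ and in $\lambda$, and they lie below every nonnegative classical supersolution. Hence \eqref{main} has a classical solution exactly when the sequence is uniformly bounded, and then its limit is the minimal solution $u_\lambda\in C^3(\overline\Omega)$. For small $\lambda$ the function $G[\one]$ is a supersolution, so the supremum $\lambda^*$ of such parameters is positive.

If $(\lambda_1,\varphi_1)$ is the first Dirichlet eigenpair, with $\varphi_1>0$, then $u=u_\lambda$ satisfies
\[
\lambda\sum_i\int_\Omega H_i(u)\varphi_1=\lambda_1\sum_i\int_\Omega u_i\varphi_1 .
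\]
The function $\varphi_1$ is comparable to $d$. By the positivity and superlinearity in (A), this identity gives $\lambda^*<\infty$ and
\begin{equation}\label{basic}
\sum_i\int_\Omega\big(u_i+H_i(u)\big)\,d\le C\qquad\text{for }\lambda_0\le\lambda<\lambda^*.
\end{equation}

From now on $\lambda_0\le\lambda<\lambda^*$, and we write
\[
u=u_\lambda,\qquad V=\lambda\,\mathbb H(u)\ge0 .
\]
The first lemma contains the stability of minimal solutions, which for two equations goes back to \cite{m}. We also need it for the adjoint system and for smaller potentials.

\begin{lemma}\label{lin}
Let $A$ be an $m\times m$ matrix with entries in $C^1(\overline\Omega)$ such that $0\le A\le V$.
\begin{enumerate}
\item[(i)] There are $\psi,\psi^*\in C^2(\overline\Omega;\R^m)$, positive in $\Omega$ and zero on $\partial\Omega$, such that
\[
-\Delta\psi=A\psi+\one,\qquad-\Delta\psi^*=A^T\psi^*+\one,\qquad\|\psi\|_1=\|\psi^*\|_1 .
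\]
\item[(ii)] Let $D\subset\Omega$ be open. If $w\in C(\overline D;\R^m)$ satisfies $-\Delta w\le Aw$ in $D$ in the sense of distributions and $w\le0$ on $\partial D$, then $w\le0$ in $D$. The same is true with $A^T$ in place of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\lambda'\in(\lambda,\lambda^*)$ and let $y=u_{\lambda'}-u\ge0$. By convexity,
\[
-\Delta y=\lambda\big(H(u_{\lambda'})-H(u)\big)+(\lambda'-\lambda)H(u_{\lambda'})\ge Ay+\delta\one,
\]
where $\delta=(\lambda'-\lambda)\min_iH_i(0)>0$. Consider the series with nonnegative terms
\[
\psi=\sum_{k\ge0}(GA)^kG[\one],\qquad\psi^*=\sum_{k\ge0}(GA^T)^kG[\one].
\]
By induction, the partial sums of the first series are at most $y/\delta$. By the symmetry of $G$ and Fubini's theorem, the $k$-th terms of the two series have the same norm $\|\cdot\|_1$. Thus $\|\psi^*\|_1=\|\psi\|_1<\infty$. We have $\psi=G[A\psi+\one]$ and $\psi^*=G[A^T\psi^*+\one]$, so a bootstrap gives the stated regularity. This proves (i).

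For (ii), choose $\epsilon>0$ with $\epsilon A\one\le\one$. Then $\tilde\psi=\psi+\epsilon\one$ satisfies $-\Delta\tilde\psi\ge A\tilde\psi$. Suppose that $\tau=\max_i\max_{\overline D}w_i/\tilde\psi_i$ is positive. Then $\tau\tilde\psi-w\ge0$, and so
\[
-\Delta(\tau\tilde\psi-w)\ge A(\tau\tilde\psi-w)\ge0 .
\]
Each component of $\tau\tilde\psi-w$ is at least $\tau\epsilon$ on $\partial D$, hence in $\overline D$. This contradicts the definition of $\tau$. For $A^T$ we use $\psi^*$ instead of $\psi$.
\end{proof}

The functions in Lemma \ref{lin} may blow up as $\lambda\uparrow\lambda^*$. After normalization, full coupling keeps all their components comparable.

\begin{lemma}\label{norm}
There are $\phi,\phi^*\in C^2(\overline\Omega;\R^m)$, zero on $\partial\Omega$, such that $\|\phi\|_1=\|\phi^*\|_1=1$ and
\begin{equation}\label{phi}
-\Delta\phi\ge V\phi,\qquad-\Delta\phi^*\ge V^T\phi^*,\qquad\phi,\phi^*\ge c\,d\,\one,\qquad\sum_i\int_\Omega(V\phi)_i\,d\le C .
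\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lin} with $A=V$ and divide $\psi$ and $\psi^*$ by their common norm. Some component satisfies $\int_\Omega\phi_j\ge1/m$, and then $\phi_j\ge c\,d$ by \eqref{hopf}. Whenever $\phi_j\ge c\,d$ and $b_{ij}\not\equiv0$, we get from \eqref{Glow} that
\[
\phi_i\ge\lambda_0G[b_{ij}\phi_j]\ge c'd .
\]
Since $B$ is irreducible, this reaches every component. The same argument applies to $\phi^*$, because $B^T$ is irreducible too. The last bound in \eqref{phi} follows from $G[V\phi]\le\phi$ and \eqref{hopf}.
\end{proof}

The next inequality is the main estimate of this section.

\begin{prop}\label{point}
There is a nonnegative function $\mu=\mu_\lambda\in C(\overline\Omega)$ such that
\begin{equation}\label{pointineq}
H_i(u)\le C+G[\mu]\quad\text{in }\Omega\quad\text{for all }i,\qquad\text{and}\qquad\int_\Omega\mu\,d\le C .
\end{equation}
If the system is symmetrizable, then also
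\begin{equation}\label{mass}
\int_\Omega\mu\le C .
\end{equation}
\end{prop}

\begin{proof}
{\it Step 1. A subsolution that vanishes on the boundary.} Set
\[
z=\lambda H(u)-\lambda H(0)+u .
\]
Then $z\in C^2(\overline\Omega;\R^m)$, $z\ge0$, and $z=0$ on $\partial\Omega$. Since $H_i$ is convex,
\[
-\Delta\big(H_i(u)\big)=\lambda\sum_j\partial_jH_i(u)H_j(u)-\sum_{j,k}\partial_{jk}H_i(u)\nabla u_j\cdot\nabla u_k\le\big(VH(u)\big)_i .
\]
With the constant vector $s_0=\lambda H(0)+\one$, we obtain
\[
-\Delta z-Vz\le\lambda H(u)+V\big(\lambda H(0)-u\big)=\lambda\big[H(u)+\mathbb H(u)(s_0-u)\big]-V\one .
\]
By convexity again, the bracket is at most $H(s_0)$. Therefore
\begin{equation}\label{zsub}
-\Delta z-Vz+V\one\le C\one .
\end{equation}

{\it Step 2. Lowering the potential.} Let $\chi=\chi_0(\sum_iu_i)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ on $[0,N]$ and $\chi_0=0$ on $[N+1,\infty)$. By \eqref{basic} we have $\int_\Omega(1-\chi)\,d\le C/N$. So we can fix $N$, independent of $\lambda$, such that
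\begin{equation}\label{chi}
\int_\Omega\chi\,b_{ij}\,d^2\ge\frac12\int_\Omega b_{ij}\,d^2\qquad\text{for all }i,j .
\end{equation}
Put $A=(1-\chi)V$, and let $\psi,\psi^*$ be given by Lemma \ref{lin} for this $A$. Where $\chi\ne0$ the solution $u$ is bounded by $N+1$, so $\chi Vz\le C\one$. Hence \eqref{zsub} gives
\begin{equation}\label{zsub2}
-\Delta z-Az+V\one\le K\one
\end{equation}
with $K$ independent of $\lambda$. By Lemma \ref{lin}(ii), $z\le K\psi$.

We claim that $\|\psi\|_1\le C$. By Green's identity and Lemma \ref{norm},
\[
1+\int_\Omega\phi^*\cdot A\psi=\int_\Omega\phi^*\cdot(-\Delta\psi)=\int_\Omega\psi\cdot(-\Delta\phi^*)\ge\int_\Omega\phi^*\cdot V\psi .
\]
We have $\phi_i^*\ge c\,d$, and $\psi_j\ge c\,d\int_\Omega\psi_j$ by \eqref{hopf}. It follows that
\[
1\ge\int_\Omega\chi\,\phi^*\cdot V\psi\ge c\sum_{i,j}\Big(\int_\Omega\psi_j\Big)\int_\Omega\chi\,b_{ij}\,d^2\ge c\,\|\psi\|_1 .
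\]
The last step uses \eqref{chi} and the fact that no column of $B$ vanishes. This proves the claim.

Now define
\[
\mu=\frac K{\lambda_0}\sum_i(A\psi+\one)_i,\qquad\text{so that}\qquad G[\mu]=\frac K{\lambda_0}\sum_i\psi_i .
\]
Then \eqref{pointineq} follows from $z\le K\psi$, the claim and \eqref{hopf}.

{\it Step 3. Symmetrizable systems.} Multiply \eqref{zsub2} by $\psi^*$ and integrate by parts. Since $z$ and $\psi^*$ vanish on $\partial\Omega$, we get
\[
\|z\|_1+\int_\Omega\psi^*\cdot V\one\le K\|\psi^*\|_1=K\|\psi\|_1\le C .
\]
In particular,
\begin{equation}\label{adj}
\|A^T\psi^*\|_1=\int_\Omega\psi^*\cdot A\one\le C .
\end{equation}
The matrix $S$ transfers this bound from $\psi^*$ to $\psi$. Since $A$ is a scalar multiple of $\mathbb H(u)$, we have $SA=A^TS$. Thus
\[
-\Delta(S\psi)=A^T(S\psi)+S\one ,
\]
and Lemma \ref{lin}(ii) for $A^T$ gives $-C\psi^*\le S\psi\le C\psi^*$. As $A^T\ge0$, we conclude from \eqref{adj} that
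\[
\|A\psi\|_1=\|S^{-1}A^TS\psi\|_1\le C\|A^T\psi^*\|_1\le C .
\]
This is \eqref{mass}.
\end{proof}

For $n\ge3$, the operator $G$ maps $L^1(\Omega)$ into $L^q(\Omega)$ for every $q<n/(n-2)$. Together with the $L^q$ theory for the Laplacian, this gives the counterpart for systems of Nedev's estimate.

\begin{cor}
Suppose that \eqref{main} is symmetrizable, that (A) and (B) hold, and that $n\ge3$. Then $u^*\in W^{2,q}(\Omega;\R^m)$ for $1<q<n/(n-2)$. In particular, $u^*\in H^1_0(\Omega;\R^m)$ when $n\le5$.
\end{cor}

\section{Regularity of extremal solutions up to four dimensions}\label{secreg}

We begin with the two regularity results.

\begin{thm}\label{thmtwo}
Suppose that $n\le4$ and that $f$ and $g$ satisfy (R). Then, at every point of the critical curve, the extremal solution $(u^*,v^*)$ of \eqref{sys} is bounded, and hence classical.
\end{thm}

\begin{thm}\label{thmgen}
Suppose that (A) and (B) hold, and let $u^*$ be the extremal solution of \eqref{main}.
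\begin{enumerate}
\item[(i)] If $n\le3$, then $u^*$ is bounded in $\Omega$.
\item[(ii)] If $n=4$, then $u^*$ is locally bounded in $\Omega$. If in addition the system is symmetrizable, then $u^*$ is bounded in $\Omega$.
\end{enumerate}
\end{thm}

The proofs need three lemmas, in which we keep the assumptions and notation of Section \ref{secstab}. By Proposition \ref{point},
\begin{equation}\label{uG2}
u_i(x)\le C+C\int_\Omega G_2(x,y)\mu(y)\,dy,\qquad\text{where}\quad G_2(x,y)=\int_\Omega G(x,\zeta)G(\zeta,y)\,d\zeta .
\end{equation}

\begin{lemma}\label{G2}
If $n\le3$, then $G_2(x,y)\le C\,d(y)$. If $n=4$, then
\[
G_2(x,y)\le C\min\bigg\{\frac{d(y)}{|x-y|},\ \Big(\frac{d(x)}{|x-y|}\Big)^{1/2}\bigg\}.
\]
\end{lemma}

\begin{proof}
For $n=2$ the functions $G(x,\cdot)$ are bounded in $L^3(\Omega)$. So the functions $G_2(x,\cdot)$ are bounded in $C^1(\overline\Omega)$, and they vanish on $\partial\Omega$.

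For $n\ge3$ we use \eqref{Gup} and the formula
\begin{equation}\label{riesz}
\int_{\R^n}|x-\zeta|^{-a}|\zeta-y|^{-b}\,d\zeta=C_{a,b}|x-y|^{n-a-b},\qquad a,b<n<a+b .
\end{equation}
Let $n=3$. By \eqref{Gup}, $\|G(x,\cdot)\|_{L^2}^2\le C\,d(x)$. If $d(x)\le2d(y)$, the bound follows from the Cauchy--Schwarz inequality. Otherwise $|x-y|\ge d(x)/2$, and \eqref{riesz} with $a=b=2$ gives
\[
G_2(x,y)\le C\,\frac{d(x)d(y)}{|x-y|}\le C\,d(y).
\]
Let $n=4$. By \eqref{Gup}, $G(x,\zeta)\le C\,d(x)^\theta|x-\zeta|^{-2-\theta}$ for $0\le\theta\le1$, and the same holds with $y$ in place of $x$. The two bounds follow from \eqref{riesz} with $(a,b)=(2,3)$ and $(a,b)=(5/2,2)$.
\end{proof}

Fix a small $\rho_0>0$ such that $\{d\le4\rho_0\}$ lies in a tubular neighbourhood of $\partial\Omega$. We require that in this set $d$ is smooth, $|\nabla d|=1$ and $4\rho_0|\Delta d|\le1/2$. Minimal solutions cannot be large inside a thin layer if they are bounded on its two faces.

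\begin{lemma}\label{thin}
For every $T>0$ there is $\ell(T)>0$, independent of $\lambda$, with the following property. Let $0\le a<b\le4\rho_0$ and $b-a\le\ell(T)$. If $u\le T\one$ on $\{d=a\}\cup\{d=b\}$, then $u\le(T+1)\one$ in $\{a\le d\le b\}$.
\end{lemma}

\begin{proof}
Define $\ell(T)$ by $\ell(T)^{-2}=\lambda^*\max_iH_i((T+1)\one)$, and set
\[
\bar w=T+1-\Big(\frac{d-a}{b-a}\Big)^2 .
\]
In the layer we have $T\le\bar w\le T+1$ and
\[
-\Delta\bar w=\frac{2+2(d-a)\Delta d}{(b-a)^2}\ge\frac1{\ell(T)^2}\ge\lambda H_i(\bar w\one)\qquad\text{for all }i .
\]
The functions in \eqref{iter} satisfy $w^k\le u\le\bar w\one$ on the two faces. By induction and the maximum principle, $w^k\le\bar w\one$ in the layer. We conclude by letting $k\to\infty$.
\end{proof}

In four dimensions the singularity of $G_2$ is integrable along a line. This produces whole parallel surfaces on which $u$ is bounded.

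\begin{lemma}\label{layer}
Let $n=4$ and $0<\rho\le\rho_0$. There are $T>0$ and $\eta\in(0,\rho]$, independent of $\lambda$, and a number $t=t_\lambda\in[\rho,2\rho]$ such that
\[
u\le(T+1)\one\quad\text{in }\{t\le d\le t+\eta\}.
\]
If the system is symmetrizable and $\rho$ is small enough, independently of $\lambda$, then this bound holds in all of $\{d\le t+\eta\}$.
\end{lemma}

\begin{proof}
In this proof $C$ is independent of $\rho$ as well. Let $M(s)=\max_i\max_{\{d=s\}}u_i$. We use \eqref{uG2}, Lemma \ref{G2} and $|x-y|\ge|d(x)-d(y)|$. For $\rho\le s\le3\rho$ they give
\[
M(s)\le C+\frac C\rho\int_{\{d<\rho/2\}}\mu\,d+C\int_{\{d\ge\rho/2\}}\Big(\frac\rho{|s-d(y)|}\Big)^{1/2}\mu(y)\,dy .
\]
For every $\tau\in\R$ we have $\int_\rho^{3\rho}|s-\tau|^{-1/2}ds\le4\rho^{1/2}$. Therefore
\[
\frac2\rho\int_\rho^{3\rho}M(s)\,ds\le C+C\int_\Omega\min\Big\{1,\frac d\rho\Big\}\,\mu\le T .
\]
By Proposition \ref{point}, we may take $T=C/\rho$ in general, and $T=C$ if the system is symmetrizable.

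Let $\eta=\min\{\rho,\ell(T)\}$. The average of $M(s)+M(s+\eta)$ over $[\rho,2\rho]$ is at most $T$. Hence $M(t)\le T$ and $M(t+\eta)\le T$ for some $t\in[\rho,2\rho]$. The first statement follows from Lemma \ref{thin} with $a=t$ and $b=t+\eta$.

In the symmetrizable case $T$ does not depend on $\rho$, so we may require $3\rho\le\ell(T)$. Then Lemma \ref{thin} applies with $a=0$ and $b=t+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgen}]
It is enough to bound $u=u_\lambda$ uniformly for $\lambda_0\le\lambda<\lambda^*$. Part (i) follows from \eqref{uG2}, Lemma \ref{G2} and \eqref{pointineq}.

Let $n=4$. Fix $\rho\le\rho_0$, and take $T,\eta,t$ from Lemma \ref{layer}. Constants may now depend on $\rho$. Set
\[
D=\{d>t+\eta/4\},\qquad\Sigma=\{t+\eta/4\le d\le t+3\eta/4\}.
\]
Interior elliptic estimates in the layer $\{t<d<t+\eta\}$ give
\begin{equation}\label{Sigma}
|u|+|\nabla u|+|D^2u|\le C\quad\text{in }\Sigma .
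\end{equation}

{\it Step 1. A one-sided bound for the Hessian of $H_i(u)$.} Let $e$ be a unit vector. By convexity,
\begin{equation}\label{Hee}
\partial_{ee}\big(H_i(u)\big)=\sum_j\partial_jH_i(u)\,\partial_{ee}u_j+\sum_{j,k}\partial_{jk}H_i(u)\,\partial_eu_j\,\partial_eu_k\ge\sum_j\partial_jH_i(u)\,\partial_{ee}u_j .
\end{equation}
Hence $w=-\partial_{ee}u$ satisfies $-\Delta w\le Vw$ in the sense of distributions. By \eqref{Sigma} and \eqref{phi}, we have $w\le C\phi$ on $\partial D$. Lemma \ref{lin}(ii), applied to $w-C\phi$, gives $w\le C\phi$ in $D$. Inserting this into \eqref{Hee}, we find
\begin{equation}\label{semi}
\partial_{ee}\big(H_i(u)\big)\ge-C\,(V\phi)_i\quad\text{in }D .
\end{equation}

Let $\xi$ be a smooth function with $0\le\xi\le1$ and $\|\xi\|_{C^2}\le C$, such that $\xi=0$ outside $D$ and $\xi=1$ in $\{d\ge t+3\eta/4\}$. Fix $i$ and put $\Psi=\xi H_i(u)\in C_c^2(\R^4)$. The derivatives of $\xi$ are supported in $\Sigma$. So \eqref{Sigma} and \eqref{semi} show that
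\[
\partial_{ee}\Psi\ge-h\quad\text{in }\R^4\quad\text{for every unit vector }e,
\]
where $h=C(1+(V\phi)_i)$ in $D$ and $h=0$ elsewhere. Since $d\ge\rho$ in $D$, the last bound in \eqref{phi} gives $\int_{\R^4}h\le C$.

{\it Step 2. The Newtonian potential of $\Psi$.} Fix $x\in\Omega$ and use polar coordinates centred at $x$, with $r=|y-x|$. Along each ray,
\[
\int_0^\infty\Psi_{rr}\,r^3\,dr=6\int_0^\infty\Psi\,r\,dr .
\]
Moreover $\int_{\R^4}\Delta\Psi=0$. The quantity $\Delta\Psi-\Psi_{rr}$ is the trace of $D^2\Psi(y)$ on the three-dimensional space orthogonal to $y-x$, so it is at least $-3h$. Consequently,
\begin{equation}\label{newton}
6\int_{\R^4}\frac{\Psi(y)}{|x-y|^2}\,dy=\int_{\R^4}\Psi_{rr}=-\int_{\R^4}(\Delta\Psi-\Psi_{rr})\le3\int_{\R^4}h\le C .
\end{equation}

{\it Step 3. Conclusion.} Since $\Psi\ge0$, we get from \eqref{Gup} and \eqref{newton} that
\[
u_i(x)=\lambda G[H_i(u)](x)\le C+\lambda^*\,G\big[(1-\xi)H_i(u)\big](x).
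\]
In $\Omega$, the function $1-\xi$ vanishes outside $\{d\le t+\eta\}\subset\{d\le3\rho\}$. If $d(x)\ge4\rho$ and $d(y)\le3\rho$, then $G(x,y)\le C\,d(y)$ by \eqref{Gup}. Thus \eqref{basic} gives $u_i\le C$ in $\{d\ge4\rho\}$. As $\rho$ is arbitrary, $u^*$ is locally bounded.

If the system is symmetrizable, we choose $\rho$ as in the last statement of Lemma \ref{layer}. Then $(1-\xi)H_i(u)\le C$ in $\Omega$, and so $u_i\le C$ in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwo}]
On the ray $\gamma=\sigma\lambda$, system \eqref{sys} is \eqref{main} with $m=2$ and $H(u,v)=(f(v),\sigma g(u))$. Condition (A) follows from (R). The system is symmetrizable because
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}0&f'(v)\\\sigma g'(u)&0\end{pmatrix}=\begin{pmatrix}\sigma g'(u)&0\\0&f'(v)\end{pmatrix}.
\]
Let $(u_\l,v_\lambda)$ be the minimal solutions, where from here on we write $u_\lambda$ for the first component.

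Suppose first that $f'(v_\lambda)\equiv0$ for all $\lambda<\lambda^*$. Then $f(v_\lambda)\equiv f(0)$, so the functions $u_\lambda$ are uniformly bounded, and hence so are the $v_\lambda$. The same holds if $g'(u_\lambda)\equiv0$ for all $\lambda<\lambda^*$.

Otherwise, since $f'(v_\lambda)$ and $g'(u_\lambda)$ are nondecreasing in $\lambda$, there is $\lambda_0<\lambda^*$ for which neither vanishes identically. Then (B) holds with $b_{12}=f'(v_{\lambda_0})$, $b_{21}=\sigma g'(u_{\lambda_0})$ and $b_{11}=b_{22}=0$. Theorem \ref{thmgen} now applies.
\end{proof}

\section{Singular extremal solutions in five and higher dimensions}\label{secsing}

The following theorem shows that the restriction $n\le4$ cannot be relaxed, even for two equations in a ball.

\begin{thm}\label{thmsing}
Suppose that $n\ge5$ and $\Omega=B_1$, and let $\Theta:[0,\infty)\to\R$ be any nondecreasing function. There are $f,g\in C^\infty([0,\infty))$ that satisfy (R) and have the following properties.
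\begin{enumerate}
\item[(i)] The functions $f',f'',g',g''$ are positive, and $f(s),g(s)\ge\Theta(s)$ for all large $s$. The quotients $ff''/(f')^2$ and $gg''/(g')^2$ lie between two positive constants that depend only on $n$.
\item[(ii)] The point $(\lambda,\gamma)=(1,1)$ is on the critical curve of \eqref{sys}. The components of the extremal solution at this point are radial, belong to $H^1_0(B_1)$, and satisfy
\[
\lim_{x\to0}u^*(x)=\lim_{x\to0}v^*(x)=\infty .
\]
\end{enumerate}
\end{thm}

We prescribe the radial solution and then read off the nonlinearities, as Villegas does for one equation in \cite{v1}. The principle that a singular stable solution of a convex problem is extremal is due to Brezis and V\'azquez \cite{bv}. Here we verify it directly.

The choice of the solution is motivated as follows. If $f$ is affine, \eqref{sys} is a fourth order equation for $u$. When $g$ has a suitable pole, as in the models of \cite{cegm}, this equation has a solution $u=\text{const}-|x|^{2-\alpha}$, and $v\sim|x|^{-\alpha}$ is unbounded. The linearized potential is of size $\alpha|x|^{-4}$, which for small $\alpha$ is controlled by Rellich's inequality exactly when $n\ge5$. We stay close to this regime until $v$ has gained a definite amount, and leave it before $u$ reaches the pole. Then we exchange the roles of $u$ and $v$ at a much smaller scale, and repeat.

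In this section
\[
\alpha=\frac1{400n^2},\qquad r=|x|,\qquad t=\log\frac1r,
\]
and radial functions are also regarded as functions of $t\in[0,\infty)$. The right-hand sides of the two equations will be $e^{p(t)}$ and $e^{q(t)}$, with $p$ and $q$ as follows.

\begin{lemma}\label{pq}
There are $p,q\in C^\infty([0,\infty))$ with $p(0)=q(0)=0$, and numbers $0=a_0<a_1<a_2<\cdots$, such that
\begin{gather}
\min\{p',q'\}=2\alpha,\qquad\max\{p',q'\}\le2+\alpha,\qquad|p''|,|q''|\le\frac{\alpha^2}2,\label{slopes}\\
a_j\ge3a_{j-1}\quad\text{and}\quad e^{2\alpha a_j}\ge\Theta(j+1)\qquad\text{for }j\ge1,\label{aj}
\end{gather}
and, for both $h=p$ and $h=q$,
\begin{equation}\label{ints}
\int_0^\infty e^{h(t)-2t}\,dt=\infty,\qquad\int_{a_j}^{a_{j+1}}e^{h(t)-2t}\,dt\le2\quad\text{for }j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $L=8/\alpha^2$. Take a smooth function $\kappa$ with $\kappa=0$ on $(-\infty,0]$, $\kappa=1$ on $[L,\infty)$ and $0\le\kappa'\le\alpha^2/4$. Write $I(h)=\int_0^\infty e^{h(t)-2t}dt$. We start with $p_0(t)=q_0(t)=2\alpha t$ and $a_0=b_0=0$, so that $I(p_0)\le1$.

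Let $j\ge1$. Suppose that $p_{j-1}$, $q_{j-1}$ and $a_{j-1}\le b_{j-1}$ have been defined, with $p_{j-1}'=q_{j-1}'=2\alpha$ on $[b_{j-1}+L,\infty)$. Then $I(p_{j-1})$ and $I(q_{j-1})$ are finite. Choose $a_j\ge3(b_{j-1}+L)$ so large that $e^{2\alpha a_j}\ge\Theta(j+1)$ and
\begin{equation}\label{tail}
\int_{a_j}^\infty\big(e^{p_{j-1}(t)-2t}+e^{q_{j-1}(t)-2t}\big)\,dt\le1 .
\end{equation}
For $b\ge a_j$ put
\[
k_b(t)=(2-\alpha)\int_0^t\big[\kappa(s-a_j)-\kappa(s-b)\big]\,ds .
\]
The derivative $k_b'$ is supported in $[a_j,b+L]$, and
\[
0\le k_b\le2(b-a_j),\qquad0\le k_b'\le2-\alpha,\qquad|k_b''|\le\alpha^2/2 .
\]

Suppose that $j$ is odd. The function $b\mapsto I(p_{j-1}+k_b)$ is continuous and equals $I(p_{j-1})$ at $b=a_j$. It tends to infinity with $b$, because $p_{j-1}+k_b$ has slope $2+\alpha$ on $[a_j+L,b]$. So we can choose $b_j$ such that $p_j=p_{j-1}+k_{b_j}$ satisfies
\[
I(p_j)=I(p_{j-1})+1,
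\]
and we set $q_j=q_{j-1}$. If $j$ is even, we do the same with $p$ and $q$ exchanged.

Let $p$ and $q$ be the increasing limits of $p_j$ and $q_j$. They agree with $p_j$ and $q_j$ on $[0,a_{j+1}]$. The intervals $[a_j,b_j+L]$ are disjoint, which gives \eqref{slopes}, and \eqref{aj} holds by construction. Also $I(p)\ge I(p_j)\to\infty$. For $j\ge1$ we have $p_j=p_{j-1}$ on $[0,a_j]$, so \eqref{tail} gives
\[
\int_{a_j}^{a_{j+1}}e^{p-2t}\,dt\le\int_{a_j}^\infty e^{p_j-2t}\,dt=I(p_j)-I(p_{j-1})+\int_{a_j}^\infty e^{p_{j-1}-2t}\,dt\le2 .
\]
For $j=0$ the integral is at most $I(p_0)\le1$. The same holds for $q$.
\end{proof}

For a nonnegative radial function $F$ in $B_1$,
\begin{equation}\label{radial}
G[F](r)=\int_r^1s^{1-n}\int_0^s\varrho^{n-1}F(\varrho)\,d\varrho\,ds .
\end{equation}
Define $u=G[e^p]$ and $v=G[e^q]$. In the variable $t$, formula \eqref{radial} reads
\begin{equation}\label{uv}
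u(t)=\int_0^t\beta_p(s)e^{p(s)-2s}\,ds,\qquad v(t)=\int_0^t\beta_q(s)e^{q(s)-2s}\,ds,
\end{equation}
where, for $h=p$ and $h=q$, the smooth function $\beta_h$ is given by
\[
\beta_h(t)=\int_0^\infty e^{-n\tau+h(t+\tau)-h(t)}\,d\tau .
\]
We have $0<h'\le3$ and $|h'(t+\tau)-h'(t)|\le\alpha^2\tau/2$. Hence
\begin{equation}\label{beta}
\frac1n\le\beta_h\le\frac1{n-3}\le\frac12,\qquad\Big|\frac{\beta_h'}{\beta_h}\Big|\le\frac{n\alpha^2}{2(n-3)^2}\le\frac\alpha4 .
\end{equation}
By \eqref{ints}, \eqref{uv} and \eqref{beta}, the maps $t\mapsto u(t)$ and $t\mapsto v(t)$ are increasing diffeomorphisms of $[0,\infty)$, and
\begin{equation}\label{incr}
u(a_{j+1})-u(a_j)\le1,\qquad v(a_{j+1})-v(a_j)\le1\qquad\text{for }j\ge0 .
\end{equation}
Since $p(t),q(t)\le(2+\alpha)t$, we also have
\begin{equation}\label{growth}
u+v\le C|x|^{-\alpha},\qquad|\nabla u|+|\nabla v|\le C|x|^{-1-\alpha}.
\end{equation}
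In particular $u,v\in H^1_0(B_1)$.

We now define $f,g\in C^\infty([0,\infty))$ by
\begin{equation}\label{fg}
f(v(t))=e^{p(t)},\qquad g(u(t))=e^{q(t)} .
\end{equation}
Then $u=G[f(v)]$ and $v=G[g(u)]$. The coefficients of the linearized system are
\begin{equation}\label{PQ}
P:=f'(v)=\frac{p'}{\beta_q}\,e^{2t+p-q},\qquad Q:=g'(u)=\frac{q'}{\beta_p}\,e^{2t+q-p}.
\end{equation}

\begin{lemma}\label{nonlin}
The functions $f$ and $g$ satisfy (R) and statement (i) of Theorem \ref{thmsing}. Moreover,
\begin{equation}\label{logPQ}
\frac\alpha2\le\frac d{dt}\log P\le4,\qquad\frac\alpha2\le\frac d{dt}\log Q\le4,\qquad\sqrt{PQ}\le\frac1{8r^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{PQ},
\[
\frac d{dt}\log P=2+p'-q'+\frac{p''}{p'}-\frac{\beta_q'}{\beta_q}.
\]
From \eqref{slopes} we get $|p'-q'|\le2-\alpha$ and $|p''/p'|\le\alpha/4$. Together with \eqref{beta}, this proves the first bound in \eqref{logPQ}. The second is proved in the same way. At each point one of $p'$ and $q'$ equals $2\alpha$, so
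\[
r^4PQ=\frac{p'q'}{\beta_p\beta_q}\le6\alpha n^2\le\frac1{64},
\]
which is the third bound.

Thus $f'(v(t))=P(t)$ is positive, has positive derivative and tends to infinity. So $f'>0$, $f''>0$, and $f$ satisfies (R). Furthermore,
\[
\frac{ff''}{(f')^2}(v(t))=\frac1{p'}\,\frac d{dt}\log P\in\Big[\frac\alpha6,\frac2\alpha\Big].
\]
If $a_j\le t\le a_{j+1}$ with $j\ge1$, then $v(t)\le j+1$ by \eqref{incr}, and \eqref{aj} gives
\[
f(v(t))\ge e^{2\alpha a_j}\ge\Theta(j+1)\ge\Theta(v(t)).
\]
The argument for $g$ is the same.
\end{proof}

The next lemma is a strict form of stability for $(u,v)$. It is the step that cannot be carried out in four dimensions.

\begin{lemma}\label{schur}
Let $W_1=r^{-3/2}(P/Q)^{1/4}$ and $W_2=r^{-3/2}(Q/P)^{1/4}$. Then $W_1,W_2\ge c\,r^{-1/2}$, and
\[
G[PW_2]\le\frac12W_1,\qquad G[QW_1]\le\frac12W_2\qquad\text{in }B_1\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
Let $W$ be either $W_1$ or $W_2$. By \eqref{logPQ}, $\frac12\le\frac d{dt}\log W\le\frac52$. In the radial variable this says that
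\[
\Big(\frac s\varrho\Big)^{1/2}W(s)\le W(\varrho)\le\Big(\frac s\varrho\Big)^{5/2}W(s)\qquad\text{for }0<\varrho\le s\le1 .
\]
Taking $s=1$ gives the lower bound for $W$. Since $n\ge5$,
\[
\int_0^s\varrho^{n-3}W(\varrho)\,d\varrho\le\frac{s^{n-2}W(s)}{n-9/2}\le2s^{n-2}W(s).
\]
Therefore, by \eqref{radial},
\[
G[r^{-2}W](r)\le2\int_r^1\frac{W(s)}s\,ds\le2W(r)\int_r^\infty\Big(\frac rs\Big)^{1/2}\frac{ds}s=4W(r).
\]
Finally, $PW_2=\sqrt{PQ}\,W_1\le\frac18r^{-2}W_1$ and $QW_1=\sqrt{PQ}\,W_2\le\frac18r^{-2}W_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsing}]
It remains to show that $\lambda^*=1$ on the ray $\gamma=\lambda$, and that $(u^*,v^*)=(u,v)$. Let $(u^k_\lambda,v^k_\lambda)$ be the iterates \eqref{iter}, that is,
\[
u^0_\lambda=v^0_\lambda=0,\qquad u_\lambda^{k+1}=\lambda G[f(v^k_\lambda)],\qquad v_\lambda^{k+1}=\lambda G[g(u^k_\lambda)].
\]
By induction,
\begin{equation}\label{below}
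u_\lambda^k\le\lambda u,\qquad v_\lambda^k\le\lambda v\qquad\text{for }0<\lambda\le1 .
\end{equation}

{\it Step 1. There is a classical solution for every $\lambda<1$.} Fix such a $\lambda$. If $a_j\le t\le a_{j+1}$ with $j\ge1$, then $v(t)\le v(a_{j-1})+2$ by \eqref{incr}. Since $v(a_{j-1})\to\infty$, it follows that $\lambda v(t)\le v(a_{j-1})$ when $j$ is large. For such $j$, by \eqref{fg} and \eqref{aj},
\[
f(\lambda v(t))\le e^{p(a_{j-1})}\le e^{3a_{j-1}}\le e^{a_j}\le e^t .
\]
The same holds for $g(\lambda u(t))$. Hence $f(\lambda v)+g(\lambda u)\le C_\lambda/|x|$ in $B_1$. The function $G[1/|x|]=(1-|x|)/(n-1)$ is bounded, so \eqref{below} shows that the iterates are uniformly bounded. Thus $\lambda^*\ge1$.

{\it Step 2. There is no classical solution for $\lambda\ge1$.} By \eqref{below} and convexity,
\[
0\le u-u_1^{k+1}=G[f(v)-f(v_1^k)]\le G[P(v-v_1^k)],\qquad0\le v-v_1^{k+1}\le G[Q(u-u_1^k)].
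\]
By \eqref{growth} and Lemma \ref{schur}, we have $u\le CW_1$ and $v\le CW_2$. Induction and Lemma \ref{schur} then give
\begin{equation}\label{conv}
0\le u-u_1^k\le C2^{-k}W_1,\qquad0\le v-v_1^k\le C2^{-k}W_2 .
\end{equation}
So the iterates for $\lambda=1$ converge in $B_1\setminus\{0\}$ to the unbounded pair $(u,v)$. A classical solution for some $\lambda\ge1$ would be a bounded upper bound for these iterates, so there is none. Hence $\lambda^*=1$.

{\it Step 3. The extremal solution.} By \eqref{below}, $u^*\le u$ and $v^*\le v$. Conversely, $u^*\ge u^k_\lambda$ and $v^*\ge v^k_\lambda$ for all $k$ and all $\lambda<1$. For fixed $k$ the iterates depend continuously on $\lambda$, so $u^*\ge u_1^k$ and $v^*\ge v_1^k$. Letting $k\to\infty$ and using \eqref{conv}, we obtain $(u^*,v^*)=(u,v)$.
\end{proof}

Theorems \ref{thmtwo} and \ref{thmsing} determine the critical dimension for \eqref{sys} under condition (R). Two related questions are not answered here. The first concerns the only case with $n\le4$ in which Theorem \ref{thmgen} gives no global bound.

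\begin{open}
Let $n=4$, and suppose that (A) and (B) hold but \eqref{main} is not symmetrizable. Is $u^*$ bounded near $\partial\Omega$ in every smooth bounded domain?
\end{open}

The second comes from the fact that, in our example, $ff''/(f')^2$ and $gg''/(g')^2$ oscillate between small and large values.

\begin{open}
Suppose that $f$ and $g$ satisfy (R), and that either $f=g$ or both are logarithmically convex. Are the extremal solutions of \eqref{sys} bounded for $5\le n\le9$?
\end{open}

\end{document}
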